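\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{sthm}{Theorem}
\newtheorem{scor}[sthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Cutting and pasting higher signatures of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every even-degree higher signature of every Gromov hyperbolic group is a cut-and-paste invariant, with no assumption on the cutting hypersurface. The reason is that the higher signatures of a closed $2m$-manifold over a hyperbolic group vanish as soon as its $m$-th $L^2$-Betti number does. They therefore vanish on even-dimensional mapping tori and open books, and the corresponding tautological classes vanish on bundles with odd-dimensional fibres.
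\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation}

Let $M$ be a closed oriented smooth manifold, $\G$ a group and $f:M\to B\G$ a map. The \emph{higher signatures} of $(M,f)$ are the numbers
$$
\sign_u(M,f)=\langle L(M)\cup f^*u,[M]\rangle,\qquad u\in H^*(\G;\Q).
$$
Say that $(M',f')$ is obtained from $(M,f)$ by \emph{cutting and pasting} if $M=X\cup_\varphi Y$ and $M'=X\cup_{\varphi'}Y$ are two gluings of the same oriented pieces, and $f$, $f'$ are homotopic on each piece. By Novikov additivity, this operation preserves the ordinary signature. Which higher signatures does it preserve? The question goes back to the study of $SK$-groups \cite{KKNO,Ne}. It was raised in this form by J.~Lott \cite{Lo} and by E.~Leichtnam, W.~L\"uck and M.~Kreck \cite{LLK}. The generators of $H^1(\Z)$ and $H^2(\Z^2)$ give higher signatures that are not preserved.

\medskip

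Two methods give positive answers. The first uses flat bundles with an indefinite Hermitian form. The signature of the middle cohomology with coefficients in such a bundle is additive, and by W.~Meyer \cite{Me} and G.~Lusztig \cite{Lus} it is a higher signature. This settles the case of surface groups \cite{Ne}. Following M.~Gromov \cite[\S8$\frac12$]{Gr}, F.~Manin, B.~Tshishiku and S.~Weinberger \cite{MTW} showed that the method reaches the invariant classes of locally symmetric spaces with nonzero Euler characteristic. They deduced that such spaces are not open books. The method is limited by the supply of flat bundles. On a closed complex hyperbolic manifold, for instance, it only produces classes of Hodge type $(p,p)$, by \cite{Si}.

The second method restricts the cutting hypersurface. For hyperbolic groups, Leichtnam, Lott and P.~Piazza \cite{LLP} proved invariance when the $\G$-cover of the hypersurface has a spectral gap in the middle degree. Under a gap condition, this was extended to many other groups in \cite{LLK}.

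\subsection{Main result}

For hyperbolic groups we answer the question in all even degrees.

\begin{sthm}\label{A}
Let $\G$ be a hyperbolic group and let $u\in H^*(\G;\Q)$ have even degree. Then $\sign_u$ is invariant under cutting and pasting.
\end{sthm}

The group may have torsion or property (T), and the fundamental groups of the manifolds are arbitrary.

The signature of a flat bundle vanishes when the cohomology carrying the intersection form is zero. Theorem \ref{A} follows from an analogue of this fact for higher signatures. Write $b^{(2)}_m(M,f)$ for the $m$-th $L^2$-Betti number of the $\G$-cover of $M$ classified by $f$.

\begin{sthm}\label{B}
Let $\G$ be a hyperbolic group, $M$ a closed oriented manifold of dimension $2m$, and $f:M\to B\G$ a map. If $b_m^{(2)}(M,f)=0$, then all higher signatures of $(M,f)$ vanish.
\end{sthm}

The hypothesis splits the $\ell^2$-chains of degree $m$ into two halves. To obtain a conclusion in $K$-theory, this splitting must be defined over the reduced $C^*$-algebra. Most of the paper is spent on this point.

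\begin{sthm}\label{C}
Let $\G$ be a hyperbolic group, and let
$$
\ell^2(\G)^{n'}\xrightarrow{\ a\ }\ell^2(\G)^n\xrightarrow{\ A\ }\ell^2(\G)^{n''}
$$
be given by matrices over $\C\G$, with $\ker A=\overline{\im a}$. Then the orthogonal projection onto $\ker A$ belongs to $M_n(C^*_r\G)$.
\end{sthm}

The closest earlier work to Theorem \ref{C} is the recent proof of the Strong Atiyah Conjecture for torsion-free subgroups of hyperbolic groups \cite{At}, which also passes through projections over the reduced $C^*$-algebra. We use no result from that paper, and we claim no priority for whatever part of Theorem \ref{C} can be extracted from it.

\subsection{Open books and fibre bundles}

\begin{scor}\label{D}
Let $\G$ be hyperbolic and let $u\in H^*(\G;\Q)$ have even degree.
\begin{enumerate}
\item If $M$ fibres over the circle or is an open book, then $\sign_u(M,f)=0$ for every $f:M\to B\G$.
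\item Let $\pi:E\to B$ be a smooth oriented bundle with closed fibres of odd dimension, and let $f:E\to B\G$. Then
$$\pi_!\big(L(T_\pi E)\cup f^*u\big)=0\in H^*(B;\Q).$$
\end{enumerate}
\end{scor}

By (1), no open book maps with nonzero degree to a closed oriented negatively curved manifold of even dimension. This was known for locally symmetric targets \cite{MTW} and in dimension four \cite{Ka}. Statement (2) was proved for surface groups by J.~Ebert \cite{Eb}.

\subsection{Final remarks}

The torus $T^2$ shows that all three theorems fail for $\G=\Z^2$. The circle shows that the parity assumptions are needed.

Gromov also asked whether a manifold mapping with degree $k$ to a fixed even-dimensional negatively curved manifold needs a number of handles linear in $k$, see \cite{MTW}. Our constants depend on the matrices $a$ and $A$, and we do not obtain such a bound.

\subsection{Organization of the paper}

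Section \ref{chains} introduces Hilbert spaces of decompositions of a vector into exponentially localized pieces. Section \ref{kernel} shows that vectors of $\ker A$ have efficient decompositions with all pieces in $\ker A$, and deduces Theorem \ref{C}. Section \ref{signature} contains the proofs of Theorems \ref{A} and \ref{B} and of Corollary \ref{D}.

\section{Weighted chains}\label{chains}

This section sets up the spaces of decompositions. Its main result, Proposition \ref{bounded}, implies that every decomposition of zero is produced, at bounded cost, by moving pieces a bounded distance.

\subsection{Notation}

Theorem \ref{C} is trivial for finite groups, so let $\G$ be infinite. Fix a word length $|\cdot|$, and put $d(x,y)=|x^{-1}y|$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. Choose $h>0$ so that balls of radius $r$ have at most $e^{hr}$ elements. Choose an integer $\delta\ge1$ such that
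\begin{itemize}
\item[(H1)] $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ for all $x,y,z$;
\item[(H2)] on any two geodesics from $1$ to $x$ and to $y$, the points at distance $l\le(x|y)$ from $1$ are at most $\delta$ apart.
\end{itemize}
Fix a geodesic spanning tree of the Cayley graph, rooted at $1$. Let $x_l$ be the ancestor of $x$ of length $l$, with $x_l=x$ for $l\ge|x|$. Let $\overline\G$ be the compact space of all finite or infinite paths $p=(p_l)$ in the tree that lead away from $1$. A finite path is identified with its endpoint.

The letter $C$ and the symbols $O(1)$ and $\asymp$ refer to \emph{universal} constants, which depend only on $\G$ and the choices above.

The \emph{excess} of a sequence of points is
$$\ex(y^0,\dots,y^k)=\sum_i d(y^{i-1},y^i)-d(y^0,y^k).$$
If $|\alpha|=l$ and $\ex(1,\alpha,w)=j$, then $(\alpha|w)=l-j/2$. So $\alpha$ lies within $j/2+\delta+1$ of $w_{\lfloor l-j/2\rfloor}$. Summing over $j$ gives
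\begin{equation}\label{count}
\sum_{|\alpha|=l}e^{-h\ex(1,\alpha,w)}\le C .
\end{equation}
The same bound holds for any two endpoints and any sphere centred at one of them.

\subsection{The flow towards the origin}

We use I.~Mineyev's averaging procedure \cite{Mi}, written as a Markov chain. For $z\neq1$, let $l$ be the largest multiple of $3\delta$ smaller than $|z|$. Let $P(z,\cdot)$ be the uniform probability on
$$\{y:\ |y|=l,\ d(y,z_l)\le\delta\}.$$
Put $P(1,\cdot)=0$. Let $f_y(z)$ be the probability that the chain started at $z$ visits $y$. Steps have length at most $4\delta$, and $f_z(z)=f_1(z)=1$.

\begin{lemma}\label{flow}
If $f_y(z)>0$, then $|y|\le|z|$ and $d(y,z_{|y|})\le2\delta$, hence $(y|z)\ge|y|-\delta$. There is a universal $s\in(0,h]$ such that
$$
|f_y(z)-f_y(x)|\le Ce^{-2s((z|x)-|y|)}\qquad\text{for all }x,y,z .
$$
\end{lemma}

\begin{proof}
The first step lands within $\delta$ of an ancestor of $z$. If $|y|=l$ and $d(y,z_l)\le2\delta$, then $d(y_{l-3\delta},z_{l-3\delta})\le\delta$ by (H2). The first claim follows by induction.

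Now run chains from $z$ and from $x$. At a positive level $l<(z|x)$ divisible by $3\delta$, their positions $y,y'$ are at most $5\delta$ apart. By (H2), $d(y_{l-3\delta},y'_{l-3\delta})\le\delta$. So each chain moves to $y_{l-3\delta}$ with probability at least $e^{-h\delta}$. Coupling the chains at each such step gives the second claim.
\end{proof}

\subsection{Weights}

Put $\theta=s/2h$. For a probability measure $\mu$ on $\G$, define
$$
\Psi(\gamma)=\sum_{w,\alpha\in\G}\mu(w)\,e^{-s|\alpha|}\,e^{-h\ex(1,\alpha,\alpha\gamma,w)},\qquad T=\Psi^{1-\theta}.
$$
Roughly, $\Psi(\gamma)$ is the probability that $\gamma$ occurs near the beginning of a $\mu$-random word. Note that $\Psi$ is linear in $\mu$. Universal constants never depend on $\mu$.

\begin{lemma}\label{psi}
The function $\Psi$ has the following properties.
\begin{enumerate}
\item $1\le\Psi(1)\le C$, and $\Psi$ is nonincreasing along geodesics from $1$.
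\item $\Psi(\gamma\beta)\ge e^{-2h|\beta|}\Psi(\gamma)$.
\item $\sum_{|\beta|=k}\Psi(\beta)\le C$.
\item $\sum_{|\beta|=k}e^{-h\ex(1,\beta,\beta\gamma)}\Psi(\beta\gamma)\le Ce^{sk}\Psi(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms with $\alpha=1$ give $\Psi(1)\ge1$. Monotonicity and (2) follow from the triangle inequality. For (3), which includes $\Psi(1)\le C$, write
$$\ex(1,\alpha,\alpha\beta,w)=\ex(1,\alpha,w)+\ex(\alpha,\alpha\beta,w)$$
and apply \eqref{count} twice. For (4), put $\alpha'=\alpha\beta$. Then $e^{-s|\alpha|}\le e^{sk}e^{-s|\alpha'|}$ and
$$
\ex(1,\beta,\beta\gamma)+\ex(1,\alpha,\alpha\beta\gamma,w)=\ex(1,\alpha,\alpha')+\ex(1,\alpha',\alpha'\gamma,w).
$$
Sum first over the points $\alpha$ at distance $k$ from $\alpha'$, using \eqref{count}.
\end{proof}

For $p\in\overline\G$ and $x\in\G$, let $i(p,x)=\lfloor(x|p_{|x|})\rfloor$. This is the level at which $x$ branches off from $p$. It is locally constant in $p$, and for $p\in\G$ it equals $(x|p)+O(1)$ by (H1). For $u:\G\to\C^n$, set
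$$
\omega_p(x)=\frac{e^{2s|x|}}{T(p_{i(p,x)})},\qquad \|u\|_p^2=\sum_x|u(x)|^2\omega_p(x).
$$
The unweighted $\ell^2$-norm is written $\|u\|_2$. By Lemma \ref{psi},
\begin{equation}\label{compare}
C^{-1}e^{2s|x|}\le\omega_p(x)\le e^{2(s+h)|x|}.
\end{equation}
The reason for letting $\mu$ vary is that a suitable $\mu$ makes a given vector cheap in all directions $p$ at once.

\begin{lemma}\label{adapt}
Let $\nu$ be a measure on $\G$ of total mass $|\nu|\in(0,\infty)$. If $\mu\ge\kappa\nu/|\nu|$ with $\kappa>0$, then for every $p\in\overline\G$,
$$
\sum_x\frac{\nu(x)}{T(p_{i(p,x)})}\le C\kappa^{\theta-1}|\nu| .
$$
\end{lemma}

\begin{proof}
We may assume $|\nu|=1$. Let $t_i=\nu\{w:i(p,w)\ge i\}$. If $i(p,w)\ge i$, then $\ex(1,p_i,w)\le\delta$ by (H2). The terms with $\alpha=1$ therefore give $\Psi(p_i)\ge e^{-h\delta}\kappa t_i$. Finally,
\[
\sum_{i:\,t_i>0}(t_i-t_{i+1})\,t_i^{\theta-1}\le\int_0^1t^{\theta-1}dt=\frac1\theta. \qedhere
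\]
\end{proof}

\subsection{Chains}

The group acts on functions by $(\gamma u)(x)=u(\gamma^{-1}x)$. A \emph{chain} is a family $g=(g_z)_{z\in\G}$ of functions $\G\to\C^n$. We think of $g_z$ as a piece located near $z$. Let $\cC_\mu$ be the Hilbert space of chains with
$$
\|g\|_\mu^2=\sum_z\|z^{-1}g_z\|_{z^{-1}}^2=\sum_{z,x}|g_z(x)|^2\omega(z,x)<\infty ,
$$
where $\omega(z,x)=\omega_{z^{-1}}(z^{-1}x)$. If $\mu'\ge\mu/2$, then $\|g\|_{\mu'}^2\le2\|g\|_\mu^2$. Define
\begin{align*}
\sigma g&=\sum_zg_z, & (Dg)_y&=g_y-\sum_zP(z,y)g_z,\\
(\iota v)_z&=v\,\mathbf 1_{\{z\}}, & (Bg)_y(x)&=\sum_z\big(f_y(z)-f_y(x)\big)g_z(x).
\end{align*}

\begin{prop}\label{bounded}
The operators $\sigma:\cC_\mu\to\ell^2(\G)^n$, $\iota:\ell^2(\G)^n\to\cC_\mu$ and $D,B:\cC_\mu\to\cC_\mu$ have norm at most $C$. For every $x$,
\begin{equation}\label{tail}
\sum_z\frac{e^{sd(z,x)}}{\omega(z,x)}\le C .
\end{equation}
Moreover $(Bg)_1=0$ and $DBg=g-\iota\sigma g$. If $c\in\cC_\mu$ and $c_1=0$, then $\sigma Dc=0$ and $BDc=c$.
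\end{prop}

\begin{proof}
All four operators act separately for each $x$, so we fix $x$. Put $l(z)=\lfloor(z|x)\rfloor$ and $q(z)=x_{l(z)}$. The function $T$ in $\omega(z,x)$ is evaluated at $z^{-1}y$, where $y$ lies on a geodesic from $z$ to $1$ and $|y|=(z|x)+O(1)$. By (H2), $y$ is at bounded distance from $q(z)$. Using Lemma \ref{psi}(2), we get
\begin{equation}\label{omega}
\omega(z,x)\asymp\frac{e^{2sd(z,x)}}{T(z^{-1}q(z))},\qquad d(z,x)=d(z,q(z))+|x|-l(z)+O(1).
\end{equation}
H\"older's inequality and Lemma \ref{psi}(3) give $\sum_{|\gamma|=k}T(\gamma)\le Ce^{\theta hk}=Ce^{sk/2}$. Hence, for $r\in\{0,s\}$ and $0\le l\le|x|$,
\begin{equation}\label{level}
\sum_{l(z)=l}\frac{e^{rd(z,x)}}{\omega(z,x)}\le Ce^{-(2s-r)(|x|-l)} .
\end{equation}
This proves \eqref{tail}, and the bound for $\sigma$ follows by Cauchy--Schwarz. The bound for $\iota$ follows from \eqref{compare}. To estimate $B$, we distinguish two kinds of points $y$.

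\smallskip
\emph{Case 1: $|y|-(y|x)\le2\delta$.} There are at most $C$ such points of each length, and for them $\omega(y,x)\asymp e^{2sd(y,x)}\asymp e^{2s(|x|-|y|)}$. Put
$$G_l^2=\sum_{l(z)=l}|g_z(x)|^2\omega(z,x).$$
By \eqref{level}, $\sum_{l(z)=l}|g_z(x)|\le Ce^{-s(|x|-l)}G_l$. Lemma \ref{flow} then gives
$$
\omega(y,x)^{1/2}|(Bg)_y(x)|\le C\sum_le^{s(l-|y|)}\min\{1,e^{-2s(l-|y|)}\}G_l=C\sum_le^{-s\left|l-|y|\right|}G_l .
$$
By Young's inequality, the sum of the squares over these $y$ is at most $C\sum_lG_l^2$.

\smallskip
\emph{Case 2: $|y|-(y|x)>2\delta$.} Here $f_y(x)=0$. Let
$$Z_k(y)=\{z:\ f_y(z)>0,\ d(y,z)=k\}.$$
For $z\in Z_k(y)$ we have $(y|z)\ge|y|-\delta>(y|x)+\delta$. By (H1), $|(z|x)-(y|x)|\le\delta$. So $q(z)$ is at bounded distance from $q=q(y)$, and
$$
\ex(z,y,x)=2\big(|y|-(y|z)-(y|x)+(z|x)\big)\le4\delta .
$$
By \eqref{omega}, $\ex(z,y,q)=O(1)$ as well. Apply Lemma \ref{psi}(4) with $\beta=z^{-1}y$ and $\gamma=y^{-1}q$, and then H\"older's inequality. This gives
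$$\sum_{z\in Z_k(y)}T(z^{-1}q)\le Ce^{3sk/2}T(y^{-1}q).$$
Since $d(z,x)\ge k+d(y,x)-4\delta$, we obtain
\begin{equation}\label{cone}
\sum_{z\in Z_k(y)}\frac{\omega(y,x)}{\omega(z,x)}\le Ce^{-sk/2}.
\end{equation}
By Cauchy--Schwarz,
$$
\omega(y,x)\Big(\sum_{z\in Z_k(y)}|g_z(x)|\Big)^2\le Ce^{-sk/2}\sum_{z\in Z_k(y)}|g_z(x)|^2\omega(z,x).
$$
For fixed $k$, each $z$ lies in at most $C$ sets $Z_k(y)$, by Lemma \ref{flow}. Sum over $y$, take square roots, and sum over $k$. This completes the bound for $B$.

\smallskip
If $P(z,y)>0$, then $\omega(y,x)\le C\omega(z,x)$. This follows from \eqref{compare} in Case 1 and from \eqref{cone} in Case 2. Hence $D$ is bounded.

For the identities, put $(Ug)_y=\sum_zf_y(z)g_z$. These sums converge absolutely at each $x$, by \eqref{tail}. Conditioning on the last step or on the first step of the Markov chain gives $DU=UD=1$. Also $Bg=U(g-\iota\sigma g)$ and $(Ug)_1=\sigma g$. The identities follow.
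\end{proof}

\section{The projection onto the kernel}\label{kernel}

We now prove Theorem \ref{C}. Put $W=\ker A=\overline{\im a}$. We first show that each $v\in\im a$ is the sum of a chain with pieces in $W$ and with norm comparable to $\|v\|_2$. There are three ingredients.
\begin{itemize}
\item The cost of decomposing a sum is controlled by the costs of its separate pieces.
\item Pieces of small $\ell^2$-norm are cheap, by a count of von Neumann dimensions.
\item A chain whose pieces almost lie in $W$ is close to a chain with pieces in $W$.
\end{itemize}

Matrices over $\C\G$ act on $\ell^2(\G)^n$ as operators of finite propagation that commute with left translations. We write $\tau$ for the unnormalized von Neumann trace. Let $\cC_\mu(W)\subset\cC_\mu$ be the closed subspace of chains with all pieces in $W$. The operator $\sigma$ maps it into $W$. Define
$$
[v]_\mu=\inf\{\|g\|_\mu:\ g\in\cC_\mu(W),\ \sigma g=v\}.
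$$
The columns of $a$ have finite support and lie in $W$. So \eqref{compare} gives a constant $C_a$, independent of $\mu$, such that
\begin{equation}\label{short}
[a\xi]_\mu\le C_a\|\xi\|_2 .
\end{equation}

\subsection{Localization}

Hyperbolic groups have finite asymptotic dimension \cite{Ro}, hence property A \cite{HRa}. That is, for all $R,\varepsilon>0$ there are functions $F_j:\G\to[0,1]$, with supports of uniformly bounded diameter, such that
\begin{equation}\label{partition}
\sum_jF_j^2=1,\qquad\sum_j|F_j(x)-F_j(y)|^2\le\varepsilon\quad\text{if }d(x,y)\le R .
\end{equation}
On operators of a Hilbert direct sum indexed by $\G$, put $\Phi(X)=\sum_jF_jXF_j$. The map $\Phi$ is unital and completely positive, and $\Phi(X)$ has finite propagation. If $X$ has propagation at most $R$, Schur's test gives $\|\Phi(X)-X\|\le\varepsilon e^{hR}\|X\|$.

\begin{lemma}\label{local}
For every $\zeta>0$ there is $N$, independent of $\mu$, such that every $g\in\cC_\mu(W)$ satisfies
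$$
[\sigma g]_\mu^2\le\zeta\|g\|_\mu^2+N\sum_z[g_z]_\mu^2 .
$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $\cC_\mu(W)$ onto the orthogonal complement of $\ker\sigma$. Then $[\sigma g]_\mu=\|\Pi g\|_\mu$. Let $D_0$ be the restriction of $D$ to $\{c\in\cC_\mu(W):c_1=0\}$, viewed as a map into $\cC_\mu(W)$.

If $g\in\cC_\mu(W)$ and $\sigma g=0$, then $(Bg)_y=\sum_zf_y(z)g_z$ lies in $W$. By Proposition \ref{bounded}, it follows that $\im D_0=\ker\sigma$ and that $C^{-1}\le D_0^*D_0\le C$. Therefore
$$
\Pi=1-D_0(D_0^*D_0)^{-1}D_0^* .
$$
Approximate the inverse by a polynomial in $D_0^*D_0$. This approximates $\Pi$ in norm by operators of finite propagation, uniformly in $\mu$. So we can choose $(F_j)$, independently of $\mu$, with $\|\Phi(\Pi)-\Pi\|\le\zeta$. Let $N$ bound the cardinalities of the supports. Then
$$
\|\Pi g\|_\mu^2\le\zeta\|g\|_\mu^2+\sum_j\|\Pi F_jg\|_\mu^2,\qquad
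\|\Pi F_jg\|_\mu^2\le N\sum_zF_j(z)^2[g_z]_\mu^2 .
$$
Summing over $j$ proves the lemma.
\end{proof}

\subsection{Small pieces}

For $\lambda>0$, let $E_\lambda$ be the spectral projection of $aa^*$ for the open interval $(0,\lambda^2)$. Then $\tau(E_\lambda)\to0$ as $\lambda\to0$. We need no information on the rate. To a chain $g$ we attach the measure
$$
\nu_g(x)=e^{2s|x|}\sum_z|g_z(zx)|^2 .
$$
By \eqref{compare}, $|\nu_g|\le C\|g\|_\mu^2$.

\begin{lemma}\label{dimension}
Let $g\in\cC_\mu(W)$ be nonzero, and assume $\mu\ge\nu_g/(2|\nu_g|)$. Then for every $\lambda>0$,
$$
\sum_z[g_z]_\mu^2\le C\,\tau(E_\lambda)\|g\|_\mu^2+2C_a^2\lambda^{-2}\sum_z\|g_z\|_2^2 .
$$
\end{lemma}

\begin{proof}
It suffices to bound the sum over a finite set $J\subset\G$. Put $u_z=z^{-1}g_z\in W$. By Lemma \ref{adapt}, $\sum_z\|u_z\|_p^2\le C\|g\|_\mu^2$ for every $p$.

Given $\xi\in\ell^2(\G)^J$, consider the chain whose piece at $y$ is $\sum_{z\in J}\xi_z(y)\,yu_z$, and let $G\xi$ be its sum. By Cauchy--Schwarz, this chain has squared norm at most $C\|g\|_\mu^2\|\xi\|_2^2$. Thus $G:\ell^2(\G)^J\to W$ is bounded and $\G$-equivariant, and
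\begin{equation}\label{G}
[G\xi]_\mu^2\le C\|g\|_\mu^2\|\xi\|_2^2 .
\end{equation}

Let $e_z$ be the Dirac function at $z$ in the summand indexed by $z$. Then $Ge_z=g_z$, and $\tau(X)=\sum_{z\in J}\langle Xe_z,e_z\rangle$ for every equivariant operator $X$ on $\ell^2(\G)^J$. Let $H$ be the orthogonal projection onto $(\ker E_\lambda G)^\perp$. By polar decomposition, $\tau(H)\le\tau(E_\lambda)$. Write
$$g_z=GHe_z+G(1-H)e_z.$$
For the first terms, \eqref{G} gives
$$
\sum_{z\in J}[GHe_z]_\mu^2\le C\|g\|_\mu^2\,\tau(H)\le C\|g\|_\mu^2\,\tau(E_\lambda).
$$
The vector $G(1-H)e_z$ lies in $\overline{\im a}\cap\ker E_\lambda$. So it has a preimage under $a$ whose norm is at most $\lambda^{-1}$ times its own. By \eqref{short},
$$
\sum_{z\in J}[G(1-H)e_z]_\mu^2\le C_a^2\lambda^{-2}\tau\big((1-H)G^*G(1-H)\big)\le C_a^2\lambda^{-2}\tau(G^*G).
$$
Since $\tau(G^*G)=\sum_{z\in J}\|g_z\|_2^2$, the lemma follows.
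\end{proof}

\subsection{Approximate solutions}

It is essential that the constant in the next lemma does not depend on $\eta$.

\begin{lemma}\label{approx}
Let $c^k\in\cC_{\mu_k}$ be a sequence of chains such that
$$\|c^k\|_{\mu_k}\le1,\qquad c_1^k=0,\qquad\sum_z\|Ac_z^k\|_2^2\to0.$$
Let $\eta>0$. For infinitely many $k$, there are a probability measure $\mu'\ge\mu_k/2$ and a chain $c'\in\cC_{\mu'}(W)$ with
$$
c'_1=0,\qquad\|c'\|_{\mu'}\le C,\qquad\sum_z\|c^k_z-c'_z\|_2^2\le\eta^2 .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: a limit distribution.} Write $c_z^k=r_z\,zu_z$ with $r_z=\|z^{-1}c_z^k\|_{z^{-1}}$, omitting the indices for which $r_z=0$. By \eqref{compare}, all $u_z$ lie in a fixed set
$$\mathcal K=\Big\{u:\ \sum_x|u(x)|^2e^{2s|x|}\le C\Big\},$$
which is convex and compact in $\ell^2(\G)^n$. Let $\rho_k$ be the measure on $\mathcal K\times\overline\G$ that gives mass $r_z^2$ to $(u_z,z^{-1})$. Its total mass is at most $1$.

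Pass to a subsequence along which $\rho_k$ converges weakly to a measure $\rho$, and the functions $\Psi_k$ attached to $\mu_k$ converge pointwise. The limit $\Psi_\infty$ satisfies Lemma \ref{psi}(1) and (2). It defines $T_\infty$ and weights $\omega_p^\infty$. We have $\int\|Au\|_2^2\,d\rho=0$, so $u\in W$ almost everywhere. Passing to the limit in finite sums over $x$, we also get
\begin{equation}\label{limit}
\int\sum_x|u(x)|^2\omega^\infty_p(x)\,d\rho(u,p)\le1 .
\end{equation}

\emph{Step 2: the new chain.} Partition $\mathcal K$ into finitely many Borel sets $O$ of diameter at most $\eta/2$, with $\rho(\partial O\times\overline\G)=0$. Let $K$ be their number. Let $l>\delta$ be an integer, to be chosen after $K$. The \emph{cells}
$$
X=O\times\{p:p_l=\beta\},\qquad|\beta|\le l,
$$
form a finite partition, and $\rho_k(X)\to\rho(X)$. Write $\beta_X$ for the element $\beta$ of the cell $X$. Let $w_X\in W\cap\mathcal K$ be the $\rho$-average of $u$ over $X$, with $w_X=0$ if $\rho(X)=0$. Put
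$$
c'_z=r_z\,zw_X\quad\text{if }(u_z,z^{-1})\in X,
$$
and $c'_z=0$ if $r_z=0$. Then $\sum_z\|c^k_z-c'_z\|_2^2\le\eta^2/4+o(1)$ as $k\to\infty$.

\smallskip
\emph{Step 3: the choice of $l$.} If $|\beta_X|=l$, define the shadow
$$S_X=\{x:\ |x|>l,\ (x|\beta_X)\ge l-\delta\}.$$
Otherwise put $S_X=\emptyset$.

Let $x\notin S_X$, and let $p$ range over the paths with $p_l=\beta_X$. Then $i(p,x)\le l$, and $i(p,x)$ varies by $O(1)$. This is clear if $|\beta_X|<l$ or $|x|\le l$. In the remaining case, (H1) gives $(x|\beta_X)\le(x|p_{|x|})\le(x|\beta_X)+\delta<l$. So $\omega_p^\infty(x)$ varies by a universal factor. Jensen's inequality and \eqref{limit} give
\begin{equation}\label{outside}
\sum_X\rho(X)\sup_{p_l=\beta_X}\ \sum_{x\notin S_X}|w_X(x)|^2\omega^\infty_p(x)\le C .
\end{equation}

If $x\in S_X$ and $p_l=\beta_X$, then $i(p,x)\ge l-\delta$, so $T_\infty(p_{i(p,x)})\le CT_\infty(\beta_X)$. Let $\nu_X$ be the measure $|w_X(x)|^2e^{2s|x|}$ on $S_X$. By Jensen's inequality again,
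$$
\sum_X\rho(X)\frac{|\nu_X|}{T_\infty(\beta_X)}\le C\int\sum_{|x|>l}|u(x)|^2\omega_p^\infty(x)\,d\rho .
$$
By \eqref{limit}, the right side tends to $0$ as $l\to\infty$. Fix $l$ so that it is at most $1/K$.

\smallskip
\emph{Step 4: the new measure.} Take $k$ so large that $T_k\ge T_\infty/2$ on the ball of radius $l$, and $\rho_k(X)\le2\rho(X)$ for all cells with $\rho(X)>0$. By Lemma \ref{psi}(3), there is a universal $C_0$ such that
$$
\mu^\sharp=\frac1{C_0K}\sum_{X:\,\nu_X\ne0}\Psi_k(\beta_X)\frac{\nu_X}{|\nu_X|}
$$
has mass at most $1$. Let $\mu'$ be any probability measure with $\mu'\ge(\mu_k+\mu^\sharp)/2$.

By \eqref{outside}, the points outside the shadows contribute at most $C$ to $\|c'\|_{\mu'}^2$. For the shadows, apply Lemma \ref{adapt} to $\nu_X$ with $\kappa=\Psi_k(\beta_X)/(2C_0K)$. Their contribution is at most
\[
C\sum_X\rho_k(X)\,\frac{K|\nu_X|}{T_k(\beta_X)}\le C. \qedhere
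\]
\end{proof}

\subsection{Efficient decompositions}

\begin{prop}\label{efficient}
There is a constant $C_W$ such that $\inf_\mu[v]_\mu\le C_W\|v\|_2$ for all $v\in\im a$.
\end{prop}

\begin{proof}
The infimum is finite by \eqref{short}. If the claim fails, there are $v^k\in\im a$ with $\inf_\mu[v^k]_\mu=1$ and $\|v^k\|_2\to0$. Choose $\mu_k$ and $g^k\in\cC_{\mu_k}(W)$ with $\sigma g^k=v^k$ and $\|g^k\|_{\mu_k}\le2$. Put $c^k=Bg^k$. This chain has norm at most $C$.

We have $c_y^k+f_yv^k\in W$ and $Av^k=0$. Therefore
$$
(Ac_y^k)(x)=\sum_{x'}A(x,x')\big(f_y(x)-f_y(x')\big)v^k(x').
$$
By Lemma \ref{flow}, $\sum_y|f_y(x)-f_y(x')|^2$ is bounded in terms of $d(x,x')$. Since $A$ has finite propagation, $\sum_y\|Ac_y^k\|_2^2$ is at most a fixed multiple of $\|v^k\|_2^2$. So Lemma \ref{approx} applies, after dividing $c^k$ by a universal constant.

Given $\eta>0$, that lemma provides an index $k$ with $\|v^k\|_2\le\eta$, together with $\mu'$ and $c'$. By Proposition \ref{bounded},
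$$
g:=g^k-Dc'=D(c^k-c')+\iota v^k .
$$
The first expression shows that $g\in\cC_{\mu'}(W)$, that $\sigma g=v^k$ and that $\|g\|_{\mu'}\le C$. The second shows that $\sum_z\|g_z\|_2^2\le C\eta^2$, because $D$ is also bounded for the unweighted norm.

Put $\mu=\frac12(\mu'+\nu_g/|\nu_g|)$. Lemmas \ref{local} and \ref{dimension} give
$$
1\le[v^k]_\mu^2\le C\zeta+CN(\zeta)\big(\tau(E_\lambda)+C_a^2\lambda^{-2}\eta^2\big).
$$
Here $C$ is universal, and $\zeta,\lambda,\eta>0$ are arbitrary. Choose $\zeta$ small, then $\lambda$, then $\eta$. The right side becomes less than $1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Let $Q$ be the orthogonal projection onto $W$, and take $(F_j)$ as in \eqref{partition}. Let $v\in\im a$. By Proposition \ref{efficient}, $v=\sigma g$ for some $\mu$ and some $g\in\cC_\mu(W)$ with $\|g\|_\mu\le2C_W\|v\|_2$. The vectors $\sum_zF_j(z)g_z$ lie in $W$. By Cauchy--Schwarz and \eqref{tail},
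\begin{align*}
\langle\Phi(1-Q)v,v\rangle&=\sum_j\|(1-Q)F_jv\|_2^2\\
&\le\sum_{j,x}\Big|\sum_z\big(F_j(x)-F_j(z)\big)g_z(x)\Big|^2
\le C(\varepsilon+e^{-sR})\,C_W^2\|v\|_2^2 .
\end{align*}
By density this holds for all $v\in W$. Since $0\le\Phi(1-Q)\le1$, it follows that $\|\Phi(1-Q)Q\|\to0$ as $\varepsilon\to0$ and $R\to\infty$.

We also have $W^\perp=\ker a^*=\overline{\im A^*}$. So the same argument gives $\|\Phi(Q)(1-Q)\|\to0$. Now
$$
\Phi(Q)-Q=\Phi(Q)(1-Q)-\Phi(1-Q)Q .
$$
Hence $Q$ is a norm limit of operators of finite propagation.

It remains to make the approximation equivariant. By N.~Ozawa's theorem \cite{Oz}, $\G$ is weakly amenable. This means that there are finitely supported functions $\phi_i\to1$, converging pointwise, such that the Schur multipliers $\phi_i(x^{-1}y)$ are uniformly completely bounded. On each operator of finite propagation, these multipliers converge in norm to the identity. By uniform boundedness, they also do so on $Q$. They map $Q$ into $M_n(\C\G)$, so $Q\in M_n(C_r^*\G)$. \qed

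\section{The signature class}\label{signature}

In this section we use Theorem \ref{C} to produce a symmetry that reverses the signature class. We then apply this to mapping tori, which become $L^2$-acyclic after twisting by a generic character.

\subsection{Hilbert--Poincar\'e complexes}

We recall the $C^*$-algebraic signature of Mishchenko and Kasparov, in the form given by N.~Higson and J.~Roe \cite{HR}. Let $\mathcal A=C_r^*\G$. A Hilbert--Poincar\'e complex of dimension $2m$ consists of a complex $(V_*,b)$ of finitely generated projective Hilbert $\mathcal A$-modules and a self-adjoint operator $S$ such that
\begin{itemize}
\item $S$ maps $V_j$ to $V_{2m-j}$, and $bS+Sb^*=0$;
\item $S$ induces an isomorphism $\ker b^*/\im b^*\to\ker b/\im b$.
\end{itemize}
The operators $b+b^*\pm S$ are then invertible. The \emph{signature class} in $K_0(\mathcal A)$ is the difference of their positive spectral projections. It is constant along norm-continuous families.

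A triangulated closed oriented $2m$-manifold with a map $f:M\to B\G$ gives such a complex, with $b$ and $S$ defined over $\C\G$. Its signature class is the image of the $K$-homology class of the signature operator under $f_*$ and the assembly map $K_0(B\G)\to K_0(\mathcal A)$, see \cite{HR}. For hyperbolic groups the assembly map is rationally injective \cite{CM,MY}. In each degree, the Chern character of the signature operator is a nonzero multiple of $L(M)\cap[M]$. So if the signature class is zero, all higher signatures of $(M,f)$ vanish.

\begin{prop}\label{vanish}
Let $\G$ be hyperbolic. Let $(V_*,b,S)$ be a Hilbert--Poincar\'e complex of dimension $2m$, with free modules and with $b$ given by matrices over $\C\G$. If its $m$-th $L^2$-Betti number is zero, then its signature class is zero.
\end{prop}

\begin{proof}
On $\ell^2$-chains of degree $m$ we have $\ker b=\overline{\im b}$. By Theorem \ref{C}, the projection $Q$ onto this subspace acts on $V_m$. Extend it by zero in the other degrees. The module $V_m$ embeds in its $\ell^2$-completion, so in degree $m$
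$$
\ker b=QV_m,\qquad\ker b^*=(1-Q)V_m .
$$
Since $S$ maps $\ker b^*$ into $\ker b$, we have $(1-Q)S(1-Q)=0$ on $V_m$.

Put $S_t=S-tQSQ$ for $0\le t\le1$. As $bQ=0$ and $Qb^*=0$, we have $bS_t+S_tb^*=0$. Also $S_t=S$ on $\ker b^*$, so $S_t$ induces the same map on homology as $S$. Thus each $(V_*,b,S_t)$ is a Hilbert--Poincar\'e complex, and all have the same signature class.

Let $I$ be the unitary involution equal to $+1$ on $V_{>m}\oplus QV_m$ and to $-1$ on $(1-Q)V_m\oplus V_{<m}$. It commutes with $b$ and $b^*$, and it anticommutes with $S_1$. So it conjugates $b+b^*+S_1$ to $b+b^*-S_1$. The two positive projections are therefore equivalent.
\end{proof}

Theorem \ref{B} follows at once.

\subsection{Mapping tori}

\begin{prop}\label{torus}
Let $\G$ be hyperbolic. If a closed oriented manifold $M$ of even dimension fibres over the circle, then the higher signatures of $(M,f)$ vanish for every $f:M\to B\G$.
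\end{prop}

\begin{proof}
For $t\in\mathrm U(1)$, twist the complex of $(M,f)$ by the flat line bundle pulled back from the circle with holonomy $t$. This gives a norm-continuous family of Hilbert--Poincar\'e complexes, each defined over $\C\G$. Their signature class does not depend on $t$. By Proposition \ref{vanish}, it suffices to find one $t$ for which the complex is $L^2$-acyclic.

Over $\C\G$, the twisted complex is chain equivalent to the mapping cone of $1-t\psi$. Here $\psi$ is the chain map induced by the monodromy on the $\G$-cover of the fibre. On $\ell^2$-chains, the eigenspaces of $\psi$ for distinct eigenvalues are linearly independent. So their von Neumann dimensions have finite sum, and only countably many of them are nonzero.

For all but countably many $t$, the operator $1-t\psi$ is therefore injective in every degree. It is then invertible over the algebra of operators affiliated with the group von Neumann algebra. The cone is acyclic over that algebra, so its $L^2$-Betti numbers vanish, see \cite[Chapter 8]{Lu}.
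\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{D}}

Since $u$ has even degree, $\sign_u$ is zero in odd dimensions. So only even-dimensional manifolds need to be considered.

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $(M',f')$ is obtained from $(M,f)$ by cutting and pasting. By \cite[Chapter 1]{KKNO}, their difference in the oriented bordism group of $B\G$ is represented by a manifold that fibres over the circle. Higher signatures are bordism invariants, so Proposition \ref{torus} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
(1) The fibred case is Proposition \ref{torus}. Let $M$ be an open book, and cut it along two opposite pages $Y$ and $Y'$. The two halves are thickenings of $Y$. On each of them, $f$ is homotopic to the retraction onto $Y$ followed by $f|_Y$. So cutting and pasting turns $(M,f)$ into $\partial(Y\times D^2)$, mapped to $B\G$ through $Y$. This bounds over $B\G$, and Theorem \ref{A} gives the claim.

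(2) The class in question has components of odd degree only. Rational homology is spanned by images of closed stably parallelizable manifolds. So we may assume that $B$ is such a manifold, of odd dimension, and evaluate the class on $[B]$. Then $L(T_\pi E)=L(E)$, and the value is $\pm\sign_u(E,f)$. The manifold $B$ is an open book, by the theorems of Alexander, T.~Lawson \cite{La} and F.~Quinn \cite{Qu}, with empty binding in dimension one. Pulling back by $\pi$ makes $E$ an open book. The value is zero by (1).
\end{proof}

\end{document}
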